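# Natural Proof Barriers for Tensor Rank via Reductions from Hypergraph Planted Clique

Claude

*Autonomous unpublished manuscript*

## Abstract

Most tensors of order $k$ and side $n$ have rank $\Theta(n^{k-1})$, but the known efficiently computable equations certify only rank $O(n^{\lfloor k/2\rfloor})$. Efremenko et al. (2018) proved that matrix rank methods cannot do better. It has remained open whether this barrier holds for all *algebraic natural proofs*, and whether such a statement follows from an established hardness assumption.

We show that the Hypergraph Planted Clique conjecture rules out every efficient equation for tensors of rank $n^{k/2+\epsilon}$. The exponent is optimal for every even $k$, and the same holds for Waring rank. The proof is an unconditional reduction that turns any equation for rank $r$ into a test for tensor PCA at signal strength about $\sqrt{n^k/r}$. One step resembles the moment-corrected hypotheses of Bresler and Jiang (2023). For order three, a separate argument gives the optimal exponent $1$ under a MinRank assumption.

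## 1 Introduction

Reductions from planted clique now explain the computational limits of many statistical problems (Berthet and Rigollet, 2013; Brennan and Bresler, 2020). Bresler and Jiang (2023) carried them from detection to recovery and refutation. They observed that these tasks fix only one of the two hypotheses, so the other can be chosen to cancel the moment that makes detection easy.

We carry such reductions to a refutation task from algebraic complexity: proving that a tensor has large rank.

**Tensor rank and its equations.** Fix $k\ge2$ and put $N=n^k$. The *rank* of $T\in(\mathbb C^n)^{\otimes k}=\mathbb C^N$ is the least number of tensors $u_1\otimes\cdots\otimes u_k$ that sum to $T$. A polynomial that vanishes on all tensors of rank at most $r$, but not at $T$, proves that both the rank and the border rank of $T$ exceed $r$.

**Definition 1 (Efficient equations).** An *equation* for $V\subseteq\mathbb C^N$ is a nonzero $P\in\mathbb Z[x_1,\dots,x_N]$ that vanishes on $V$. A sequence of sets *has efficient equations* if infinitely many of them have an equation $P$ such that:

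1. the degree of $P$ and the bit lengths of its coefficients are $N^{O(1)}$;
2. Boolean circuits of size $(Nb)^{O(1)}$ evaluate $P$ at integer points with $b$-bit entries.

These are the algebraic natural proofs of Forbes et al. (2018) and Grochow et al. (2017), with cost measured in bit operations. The definition covers all constant-free arithmetic circuits of polynomial size and formal degree, and polynomial-size determinants with such entries. It does not cover circuits with arbitrary complex constants.

Our hardness assumption is the following (Zhang and Xia, 2018; Luo and Zhang, 2020). Let $G_k(M)$ be the $k$-uniform hypergraph on $M$ vertices in which each hyperedge appears independently with probability $1/2$. Obtain $G_k(M,K)$ by adding all hyperedges inside a uniformly random set of $K$ vertices.

**Conjecture 2 ($\mathrm{HPC}_k$).** Fix $\gamma>0$ and a sequence $K_M\le M^{1/2-\gamma}$. For every polynomial-size family of randomized Boolean circuits, the acceptance probabilities on $G_k(M)$ and $G_k(M,K_M)$ differ by at most $1/2$ for all large $M$.

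For $k=2$ this is the planted clique conjecture. We state it for circuits because equations are a non-uniform notion.

### 1.1 Computational feasibility of rank certificates

**Existence.** Equations of polynomial degree exist up to rank $n^{k-1}/(2k)$, which is within a constant factor of the largest possible rank. This follows from the counting argument of Kumar and Volk (2021); see Proposition 9.

**Efficient equations.** Flatten $T$ into an $n^{\lfloor k/2\rfloor}\times n^{\lceil k/2\rceil}$ matrix. A maximal minor is an efficient equation for every rank below $n^{\lfloor k/2\rfloor}$. More elaborate flattenings improve the constant (Landsberg and Ottaviani, 2015).

Efremenko et al. (2018) showed that rank methods based on linear maps into matrices stop at $2^kn^{\lfloor k/2\rfloor}$, and Garg et al. (2019) extended the class of methods covered. For $k=3$, Kothari et al. (2024) proved an $O(n)$ barrier for flattenings of constant degree.

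**A barrier via reduction?** Each of these barriers restricts the form of the equation. The Boolean barrier of Razborov and Rudich (1997) restricts only running time, and it follows from standard cryptographic assumptions. An algebraic counterpart with comparable evidence has been sought by Aaronson and Drucker (2008), Forbes et al. (2018) and Grochow et al. (2017). For tensor rank, the question is:

> *Can any efficient equation beat flattenings by a polynomial factor?*

The difficulty for a reduction is that equations are exact and planted problems are noisy. A Gaussian tensor has generic rank with or without a planted spike. An equation is therefore almost surely nonzero under both hypotheses.

### 1.2 Contributions

- We convert any equation for rank $r$ into a test for tensor PCA at signal strength $n^{\delta}\sqrt{N/r}$ (Theorem 7). This step is unconditional.
- Under $\mathrm{HPC}_k$, tensors of rank $n^{k/2+\epsilon}$ have no efficient equations (Theorem 8). This answers the question in the negative for every even order.
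- Under a MinRank assumption, the answer is also negative for order three (Theorem 11).
- We deduce barriers for Waring rank, depth-three formulas and depth-two linear circuits (Corollary 12).

| Order | Efficient equations known up to | Ruled out here from | Polynomial-degree equations exist up to |
|---|---|---|---|
| even $k\ge4$ | $\Theta(n^{k/2})$ | $n^{k/2+\epsilon}$ (HPC) | $\Theta(n^{k-1})$ |
| odd $k$ | $\Theta(n^{(k-1)/2})$ | $n^{k/2+\epsilon}$ (HPC) | $\Theta(n^{k-1})$ |
| $k=3$ | $\Theta(n)$ | $n^{1+\epsilon}$ (MinRank) | $\Theta(n^2)$ |

For odd $k\ge5$ a factor of $\sqrt n$ remains. We do not prove a barrier for polynomial-size arithmetic circuits in general.

### 1.3 Reductions and other evidence for hardness

**Conditional barriers.** Bläser et al. (2018) showed, under a worst-case assumption, that efficient equations cannot cut out certain matrix completion varieties. That conclusion still allows an efficient equation that certifies almost every point, which ours excludes. Kumar et al. (2022) excluded all efficient equations for VNP, assuming that the permanent is exponentially hard. Their proof uses the exponential sums available in VNP. In the other direction, Chatterjee et al. (2020) gave efficient equations for easy polynomials whose coefficients are small integers.

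**Average-case evidence.** Wein (2023) proved low-degree hardness of decomposing random tensors of rank above $n^{k/2}$. De and Kunisky (2026) study testing between sums of random rank-one tensors and Gaussian tensors, and find a computational gap once Gaussian noise is added. These works concern random models and do not address exact equations. Vaikuntanathan and Zamir (2025) construct pseudorandom matrices with small linear circuits, which bears on Corollary 12(c).

## 2 Reduction Techniques Overview

For $1\le\kappa\le n$, let $\mathcal S_\kappa\subset\mathbb R^N$ consist of the unit tensors $u_1\otimes\cdots\otimes u_k$ in which each $u_j$ has exactly $\kappa$ nonzero entries, all equal to $\pm\kappa^{-1/2}$. Let $X_t$ be the set of complex linear combinations of at most $t$ members of $\mathcal S_\kappa$. An equation for rank $r$ is in particular an equation for $X_r$.

Throughout, $Z,Z',Z''$ are independent standard Gaussian vectors in $\mathbb R^N$. *Tensor PCA* (Richard and Montanari, 2014) is the problem of testing
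$$H_0:\ Z\qquad\text{versus}\qquad H_1:\ Z+\lambda S,\quad S\in\mathcal S_\kappa .$$

### 2.1 Selecting hypotheses

The statistic that we extract from an equation has means under $H_0$ and $H_1$ that differ by an inverse polynomial. This alone contradicts nothing, since the squared norm also has such an advantage.

Our remedy can be viewed as a change of the null, like that of Bresler and Jiang (2023). They correct its first moment, and we correct its first $D$ moments. The signed measure with Gaussian density
$$\sum_{j\le D}\frac{s^j}{j!}\mathrm{He}_j(\langle S,z\rangle)$$
has the same moments up to order $D$ as $Z+sS$. The advantage of a statistic $A$ against this corrected null is $\mathbb E(A-A_{\le D})(Z+sS)$, where $A_{\le D}$ is the Hermite projection of $A$ to degree at most $D$.

An inverse-polynomial advantage of this kind can be amplified. The method of removing the low-degree part and applying a noise operator is due to Nagda and Raghavendra (2025). We prove the Gaussian version that we need, with $U_\tau$ the Ornstein–Uhlenbeck operator.

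**Lemma 3 (Amplification).** Let $A:\mathbb R^N\to[-B,B]$ be measurable, let $S$ be a unit vector, and let $\lambda,\theta>0$, $\tau\in(0,1)$ and $D\ge1$. Suppose that $\Delta=\mathbb E(A-A_{\le D})(Z+\tau\lambda S)$ is nonzero. Then $f=U_\tau(A-A_{\le D})$ satisfies
$$\mathbb P\big[|f(Z)|>\theta\big]\le\Big(\frac{B\tau^{D+1}}{\theta}\Big)^2,$$
$$\mathbb P\big[|f(Z+\lambda S)|\le3\theta\big]\le\Big(\frac{B\tau^{D+1}}{\theta}\Big)^2+CD\Big(\frac{4\theta}{|\Delta|}\Big)^{1/D},$$
where $C$ is an absolute constant.

### 2.2 Signal transformation

We pass from hyperedges to Gaussian entries with a known gadget.

**Lemma 4 (Rejection kernels; Ma and Wu, 2015; Brennan et al., 2018).** Let $0<\mu<\ln2/\big(2\sqrt{6\ln R+2\ln2}\big)$. There is a randomized map $\mathrm{rk}:\{0,1\}\to\mathbb R$, computable in $\mathrm{poly}(R)$ time, such that $\mathrm{rk}(1)$ and $\mathrm{rk}(\mathrm{Bern}(1/2))$ are within total variation $O(R^{-3})$ of $\mathcal N(\mu,1)$ and $\mathcal N(0,1)$, respectively.

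### 2.3 Degree along rank-one directions

The $n\times n$ determinant has degree $n$, but its degree along any rank-one direction is at most one. Every equation yields a polynomial with a similar property.

**Lemma 5 (Directional degree).** Let $P$ be an equation for $X_r$ of degree at most $L$, with $r\ge1$. There are an integer point $x$ with $\|x\|_\infty\le rL$ and an integer $1\le m\le L$ with the following property. The degree-$m$ homogeneous part $Q$ of $y\mapsto P(x+y)$ is nonzero, and
$$\deg_s Q(y+sS)\le\frac{m\ln L}{r}\qquad\text{for all }y\in\mathbb C^N,\ S\in\mathcal S_\kappa .$$

It is classical that equations of secant varieties vanish to high order on the underlying variety (see Sidman and Sullivant, 2009). Our proof finds a number of summands at which the order of vanishing hardly drops.

### 2.4 A logarithmic potential

Our statistic is $\ln|Q|$ at a complex Gaussian point.

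**Lemma 6 (Potential).** Let $Q\ne0$ be homogeneous of degree $m\ge1$, with degree at most $\eta m$ along every direction in $\mathcal S_\kappa$. Let $W=Z+iZ'$, and let $S$ be independent and uniform in $\mathcal S_\kappa$. Put
$$\|Q\|^2=\mathbb E|Q(W)|^2,\qquad F=\frac1m\ln\frac{|Q|}{\|Q\|},\qquad\varphi(s)=\mathbb E F(W+sS).$$
Then:

- (a) $\mathbb P[|F(W)|>t]\le Cme^{-t}$ for all $t>0$;
- (b) $0\le\varphi(2s)-\varphi(s)\le\eta$ for all $s\ge0$;
- (c) $\frac12\mathbb E[F(W)\,\mathrm{He}_2(\langle S,Z\rangle)]=\frac1{4N}$.

By (c), the mean of $F$ under the corrected null is a polynomial of degree $D$ in $s$ with quadratic term $s^2/4N$. Such a polynomial cannot obey (b) once $s^2/N\gg\eta$. So $F$ must separate the planted distribution from the corrected null at some $s$ not much larger than $\sqrt{\eta N}\approx\sqrt{N/r}$.

## 3 Detection from Equations

The lemmas combine into the following reduction, proved in Appendix C.

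**Theorem 7 (Equations give tests).** Fix $k\ge2$ and $\delta\in(0,1)$. Let $n$ be large and $1\le\kappa\le n$. Let $P$ be an equation for $X_r$ whose degree and coefficient bit lengths are at most $L$, where $N\le L\le\exp(n^{\delta/2})$. Suppose that
$$n^\delta\sqrt{N/r}\le\lambda\le\sqrt N .$$
Then there is a randomized Boolean circuit $\Phi$ of size $L^{O(1)}$, with gates that evaluate $P$ at integer points, such that
$$\mathbb P[\Phi(Z)=1]\le2N^{-4}\qquad\text{and}\qquad\max_{S\in\mathcal S_\kappa}\mathbb P[\Phi(Z+\lambda S)=0]=o(1).$$
The circuit reads $L^{O(1)}$ bits of each coordinate. The implied constants depend only on $k$ and $\delta$.

For example, take $k$ even and let $P$ be the determinant of a square flattening. The theorem then gives a test at $\lambda\approx n^{k/4+\delta}$, which recovers the known algorithmic exponent of tensor PCA.

## 4 Hardness of Certifying Tensor Rank

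### 4.1 Arbitrary order

**Theorem 8 (Barrier for tensor rank).** Fix $k\ge2$ and $\epsilon\in(0,1)$, and assume $\mathrm{HPC}_k$. Put $r=\lceil n^{k/2+\epsilon}\rceil$ and $\kappa=\lfloor n^{1/2-\epsilon/(4k)}\rfloor$. Then $X_r$ has no efficient equations. In particular, the tensors of rank at most $r$ have none.

The conclusion about rank also follows from Theorem 7 with $\kappa=n$ and $\delta=\epsilon/4$, if one assumes instead that dense tensor PCA is hard at $\lambda=n^{k/4-\epsilon/4}$.

The obstruction is computational, since equations of polynomial degree exist far beyond this rank.

**Proposition 9 (After Kumar and Volk, 2021).** For $r\le n^{k-1}/(2k)$, the tensors of rank at most $r$ have an equation of degree at most $2kN^2+1$.

### 4.2 Order three

Tensor PCA is easy above $n^{k/4}$, so Theorem 7 cannot give an exponent below $k/2$. For $k=3$ we close the remaining gap with a problem over finite fields.

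**Conjecture 10 (MinRank).** Fix $\epsilon\in(0,1)$. Take sequences $K\le n$ and $\rho<n$ with $K\rho\ge n^{1+\epsilon}$, and primes $n\le p\le n^{O(1)}$. Draw $M_1,\dots,M_K\in\mathbb F_p^{n\times n}$, $s\in\mathbb F_p^K$ and $U,V\in\mathbb F_p^{n\times\rho}$ uniformly. For all large $n$, polynomial-size randomized circuits have advantage at most $1/2$ in distinguishing
$$\Big(M_1,\dots,M_K,\ \sum_i s_iM_i+UV^\top\Big)$$
from $K+1$ uniform matrices.

MinRank is an established cryptographic problem (Courtois, 2001), although it is usually used with other parameters. Linearization solves it when $K\rho\ll n$. As far as we know, the attacks of Kipnis and Shamir (1999) and Bardet et al. (2020) take superpolynomial time throughout the stated range. Only the next theorem uses this conjecture.

**Theorem 11 (Barrier for order three).** Assume Conjecture 10. For every $\epsilon>0$, the $n\times n\times n$ tensors of rank at most $n^{1+\epsilon}$ have no efficient equations.

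## 5 Waring Rank, Formulas and Linear Circuits

The *Waring rank* of a form of degree $k$ is the least number of $k$th powers of linear forms that sum to it. We identify a form with its vector of coefficients.

**Corollary 12.** Fix $k\ge2$ and $\epsilon>0$, and assume $\mathrm{HPC}_k$. The following sets have no efficient equations:

- (a) forms of degree $k$ in $n$ variables with Waring rank at most $n^{k/2+\epsilon}$;
- (b) such forms with homogeneous $\Sigma\Pi\Sigma$ formulas of size at most $n^{(k+1)/2+\epsilon}$;
- (c) for $k=2$, the $n\times n$ matrices $UV$ whose two factors have at most $n^{3/2+\epsilon}$ nonzero entries in total.

Part (a) is tight for even $k$, because the determinant of the middle catalecticant matrix is an efficient equation for Waring rank below $\binom{n+k/2-1}{k/2}$. Part (c) concerns depth-two linear circuits and needs only ordinary planted clique. The same exponent arises from learning parity with noise, in the low-rank-plus-sparse construction of Vaikuntanathan and Zamir (2025).

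## 6 Open Problems

1. Is $n^{\lfloor k/2\rfloor}$ the limit of efficient equations for odd $k\ge5$? Can Theorem 11 be based on a more standard assumption?
2. Can arbitrary complex constants be allowed in the equation, under a Boolean hardness assumption?
3. Corollary 12(b) stops near size $\sqrt N$. Can a reduction reach size $N^{\epsilon}$, or all of VP?

## Appendix A Notation and Preliminaries

The norm $\|\cdot\|_2$ of a function is taken under the standard Gaussian measure, and $C$ denotes absolute constants. The polynomials $\mathrm{He}_j$ are the monic Hermite polynomials, so $\mathrm{He}_2(t)=t^2-1$. The operator
$$U_\tau h(y)=\mathbb E\,h\big(\tau y+\sqrt{1-\tau^2}\,Z''\big)$$
multiplies the degree-$j$ Hermite component of $h$ by $\tau^j$.

For a unit vector $S$, the likelihood ratio of $Z+sS$ with respect to $Z$ is
$$e^{s\langle S,z\rangle-s^2/2}=\sum_{j\ge0}\frac{s^j}{j!}\mathrm{He}_j(\langle S,z\rangle).\tag{1}$$
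Its $L^2$ norm is $e^{s^2/2}$.

**Anticoncentration (Carbery and Wright, 2001).** For a nonzero real polynomial $q$ of degree at most $d$ in standard Gaussian variables, where $d\ge1$, and every $\alpha>0$,
$$\mathbb P\big[|q|\le\alpha\|q\|_2\big]\le Cd\,\alpha^{1/d}.\tag{2}$$

**Symmetry.** Let $\mathcal G$ be the group that applies a signed permutation in each of the $k$ modes. It acts orthogonally on $\mathbb R^N$ and transitively on $\mathcal S_\kappa$. A uniform $S\in\mathcal S_\kappa$ can be sampled with independent factors, each of covariance $I/n$. Hence $\mathbb E\,SS^\top=I/N$. In particular $\mathcal S_\kappa$ spans $\mathbb C^N$, so $r<N$ whenever $X_r$ has an equation.

We also use that a nonzero polynomial of degree at most $d$ is nonzero at some point with entries in $\{0,\dots,d\}$.

## Appendix B Proofs of the Lemmas

### B.1 Proof of Lemma 3

The function $A-A_{\le D}$ has norm at most $B$ and has only components of degree above $D$. So $\|f\|_2\le B\tau^{D+1}$, and Chebyshev's inequality gives the first bound.

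Put $H(z)=(A-A_{\le D})(z+\tau\lambda S)$ and $g(z)=f(z+\lambda S)$. By the definition of $U_\tau$, we have $g=U_\tau H$. A translate of $A_{\le D}$ is still a polynomial of degree at most $D$. So the components of $H$ above degree $D$ are those of $A(\cdot+\tau\lambda S)$, which is bounded by $B$. Therefore
$$\|g-g_{\le D}\|_2\le B\tau^{D+1},\qquad\|g_{\le D}\|_2\ge|\mathbb E g|=|\mathbb E H|=|\Delta|.$$

If $|g(Z)|\le3\theta$, then either $|(g-g_{\le D})(Z)|>\theta$ or $|g_{\le D}(Z)|\le4\theta$. Bound the first event by Chebyshev's inequality and the second by (2). ∎

### B.2 Proof of Lemma 5

Let $m_t$ be the least order of vanishing of $P$ at a point of $X_t$. The sets $X_t$ increase from $X_0=\{0\}$, and $P$ vanishes on $X_r$. Hence
$$L\ge m_0\ge m_1\ge\dots\ge m_r\ge1 .$$
The $r$ ratios $m_{t+1}/m_t$ have product at least $1/L$. So for some $t<r$,
$$\frac{m_{t+1}}{m_t}\ge L^{-1/r}\ge1-\frac{\ln L}{r}.$$
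Fix this $t$, and put $m=m_t$ and $m'=m_{t+1}$.

Some partial derivative of $P$ of order $m$ is not identically zero on the span of some $t$ members of $\mathcal S_\kappa$. Rescale these members to have entries in $\{0,\pm1\}$. The derivative is then nonzero at a combination $x$ of them with coefficients in $\{0,\dots,L\}$. Thus $x\in X_t$ is an integer point, $\|x\|_\infty\le rL$, and $Q\ne0$.

Fix $y$ and $S$. For every $a\in\mathbb C$, the point $x+aS$ lies in $X_{t+1}$, so $P$ vanishes there to order at least $m'$. It follows that the polynomial
$$(a,u)\mapsto P\big(x+a(S+uy)\big)$$
is divisible by $u^{m'}$. So is its coefficient of $a^m$, which is $Q(S+uy)$.

By homogeneity, the coefficient of $u^j$ in $Q(S+uy)$ equals the coefficient of $s^{m-j}$ in $Q(y+sS)$. Hence $\deg_sQ(y+sS)\le m-m'\le m\ln L/r$. ∎

### B.3 Proof of Lemma 6

**(a)** Markov's inequality for $|Q|^2$ gives $\mathbb P[F(W)>t]\le e^{-2mt}$. One of $\mathrm{Re}\,Q$ and $\mathrm{Im}\,Q$ is a real polynomial in $(Z,Z')$ of norm at least $\|Q\|/\sqrt2$. Applying (2) to it gives $\mathbb P[F(W)<-t]\le Cme^{-t}$. In particular $F\in L^2$, so $F(W+sS)$ is integrable by (1) and Cauchy–Schwarz.

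**(b)** Homogeneity gives $F(\zeta w)=F(w)+\ln|\zeta|$. Also $e^{-i\omega}W$ has the law of $W$ for every real $\omega$. Hence
$$\varphi(s)=\mathbb E\,\frac1{2\pi}\int_0^{2\pi}F(W+se^{i\omega}S)\,d\omega .$$
Almost surely $Q(W)\ne0$, and then $Q(W+\zeta S)=c\prod_{j=1}^{d}(\zeta-\zeta_j)$ with $c\ne0$, all $\zeta_j\ne0$, and $d\le\eta m$. By Jensen's formula, the average over $\omega$ equals
$$\frac1m\Big(\ln|c|+\sum_{j=1}^d\ln\max\{s,|\zeta_j|\}\Big).$$
Doubling $s$ raises each summand by an amount in $[0,\ln2]$. This proves (b).

**(c)** Averaging over $S$ turns $\mathrm{He}_2(\langle S,Z\rangle)$ into $(\|Z\|^2-N)/N$. The map $W\mapsto iW$ preserves $F$ and the law of $W$, and it exchanges $\|Z\|$ with $\|Z'\|$. With $Y=\|W\|^2\sim\chi^2_{2N}$, this gives
$$\tfrac12\mathbb E\big[F(W)\,\mathrm{He}_2(\langle S,Z\rangle)\big]=\frac1{4N}\mathbb E\big[F(W)(Y-2N)\big].$$
Now $F(W)=\frac12\ln Y+F(W/\|W\|)$, and the second term is independent of $Y$. Integration by parts gives $\mathbb E[(Y-2N)h(Y)]=2\,\mathbb E[Yh'(Y)]$, which equals $2$ for $h=\ln$. So $\mathbb E[F(W)(Y-2N)]=1$. ∎

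## Appendix C Proof of Theorem 7

Take $Q$ from Lemma 5. Apply Lemma 6 with $\eta=\ln L/r\le n^{\delta/2}/r$. Set
$$B=2N,\qquad D=\lceil12k/\delta\rceil,\qquad\sigma=\lambda n^{-\delta/2},\qquad\theta=N^{-2}.$$
The assumption on $\lambda$ gives $\sigma^2/N\ge n^\delta/r$ and $\sigma^2\le N$.

**Step 1: a bounded, symmetric statistic.** Let $\bar F$ be $F$ clipped to $[-B,B]$. By Lemma 6(a),
$$\|F-\bar F\|_2^2\le\int_0^\infty2t\,Cme^{-B-t}\,dt\le2CLe^{-2N}.\tag{3}$$
Define $A(y)=\mathbb E\,\bar F(gy+iZ')$, where $g$ is uniform in $\mathcal G$. For a fixed $S\in\mathcal S_\kappa$, put
$$a(s)=\mathbb EA(Z+sS),\qquad q(s)=\mathbb EA_{\le D}(Z+sS).$$
Neither function depends on $S$, because $A$ and $A_{\le D}$ are $\mathcal G$-invariant.

The pair $(gZ,gS)$ consists of a standard Gaussian vector and an independent uniform element of $\mathcal S_\kappa$. So $a(s)$ is $\varphi(s)$ with $\bar F$ in place of $F$. By (1), (3) and Cauchy–Schwarz, for large $n$,
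$$|a(s)-\varphi(s)|\le\sqrt{2CL}\,e^{-N+s^2/2}\le e^{-N/3}\qquad(0\le s\le\sigma).\tag{4}$$

By (1), $q(s)=\sum_{j\le D}c_js^j$ with $c_j=\mathbb E[A(Z)\mathrm{He}_j(\langle S,Z\rangle)]/j!$. The same change of variables, together with Lemma 6(c) and (3), gives
$$\Big|c_2-\frac1{4N}\Big|\le e^{-N/3}.$$

**Step 2: advantage against the corrected null.** The polynomial $\psi(s)=q(2s)-q(s)$ has degree at most $D$ and quadratic coefficient $3c_2\ge1/(2N)$. All norms on polynomials of degree at most $D$ are equivalent. Rescaling $[0,\sigma/2]$ to $[0,1]$, we obtain a constant $\beta=\beta(D)>0$ with
$$\max_{0\le s\le\sigma/2}|\psi(s)|\ge\frac{\beta\sigma^2}{N}\ge\frac{\beta n^\delta}{r}.$$
On the other hand, Lemma 6(b) and (4) give
$$\max_{0\le s\le\sigma/2}|\psi(s)|\le\frac{n^{\delta/2}}r+2e^{-N/3}+2\max_{0\le s\le\sigma}|a(s)-q(s)|.$$
Recall that $r<N$ and note that $a(0)=q(0)$. So for large $n$ there is $s_*\in(0,\sigma]$ with $|a(s_*)-q(s_*)|\ge1/N$.

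**Step 3: amplification.** Put $\tau=s_*/\lambda\le n^{-\delta/2}$ and $f=U_\tau(A-A_{\le D})$. Then $B\tau^{D+1}\le2N\cdot N^{-6}\le N^{-4}$. Lemma 3 applies with $|\Delta|\ge1/N$ for every $S\in\mathcal S_\kappa$, and gives
$$\mathbb P\big[|f(Z)|>\theta\big]\le N^{-4},$$
$$\mathbb P\big[|f(Z+\lambda S)|\le3\theta\big]\le N^{-4}+CD(4/N)^{1/D}=o(1).$$

On input $y$, the test $\Phi$ first rejects if some coordinate has absolute value above $N$. This has probability $o(1)$ under either hypothesis. Otherwise it estimates $f(y)$ to within $\theta$, with failure probability at most $N^{-4}$. It accepts if the estimate exceeds $2\theta$ in absolute value. The stated error bounds follow.

**Step 4: computing the estimate.** We have
$$f(y)=\mathbb E\,\bar F\Big(g\big(\tau y+\sqrt{1-\tau^2}Z''\big)+iZ'\Big)-U_\tau A_{\le D}(y).$$
The second term has $N^{O(D)}$ coefficients in the orthonormal Hermite basis, each at most $B$ in absolute value. We hard-wire them, along with $\tau$, to $L^{O(1)}$ bits. By Hoeffding's inequality, an average of $N^8$ samples approximates the first term to within $\theta/2$, except with exponentially small probability.

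It remains to evaluate $\bar F$ at these samples. Except with exponentially small probability, they all lie in the ball of radius $N^2$. Monomials in $W$ are orthogonal and have norm at least one, so every coefficient of $Q/\|Q\|$ has modulus at most one. Also, $\bar F$ is an $e^{Bm}$-Lipschitz function of $|Q|/\|Q\|$. Hence $\bar F$ is $\exp(L^{O(1)})$-Lipschitz on this ball. It therefore suffices to know $y$ and the Gaussian samples to $L^{O(1)}$ bits.

At such a dyadic point, $Q$ can be computed exactly from the hard-wired $x$ and $m$:

1. For an integer vector $v$, interpolate $t\mapsto P(x+tv)$ from $t=0,\dots,L$. The coefficient of $t^m$ is $Q(v)$.
2. For integer vectors $v,v'$, interpolate $t\mapsto Q(v+tv')$ and evaluate at $t=i$.
3. Remove the common dyadic denominator by homogeneity.

Finally, $Q$ has integer coefficients of $L^{O(1)}$ bits. So $0\le\ln\|Q\|\le L^{O(1)}$, and this number can be hard-wired to the required precision. With $L^{O(1)}$ bits throughout, the rounding errors total less than $\theta/2$. The circuit has size $L^{O(1)}$. ∎

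## Appendix D Proofs for Tensor Rank

### D.1 Proof of Theorem 8

Suppose that $X_r$ has efficient equations, and consider only the infinitely many $n$ for which they are given. Put
$$\delta=\epsilon/4,\qquad\mu=\frac1{20\sqrt{\ln N}},\qquad\lambda=\mu\kappa^{k/2}=n^{k/4-\epsilon/8-o(1)}.$$
For large $n$ we have $n^\delta\sqrt{N/r}\le n^{k/4-\epsilon/4}\le\lambda\le\sqrt N$. Theorem 7 with $L=N^{O(1)}$ therefore gives a test $\Phi$. Replacing its evaluation gates by Boolean circuits keeps its size polynomial.

We use $\Phi$ to distinguish $G_k(kn)$ from $G_k(kn,k\kappa)$. On the input hypergraph, run $N$ trials with independent randomness, and accept if any trial accepts. Each trial does the following.

1. Split the vertices uniformly at random into $k$ ordered parts of size $n$.
2. Form the $\{0,1\}$-tensor that records the hyperedges with one vertex in each part.
3. Apply Lemma 4 independently to every entry, with mean $\mu$ and $R=N^2$, computing the bits that $\Phi$ reads. Run $\Phi$ on the result.

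*Null case.* In each trial the tensor is within total variation $O(N\cdot N^{-6})$ of $Z$. By a union bound, we accept with probability at most $N\big(2N^{-4}+O(N^{-5})\big)=o(1)$.

*Planted case.* Call a partition balanced if every part contains exactly $\kappa$ clique vertices. The probability of the intersection sizes $(\kappa_1,\dots,\kappa_k)$ is proportional to $\prod_j\binom n{\kappa_j}$. By log-concavity of binomial coefficients, this is largest in the balanced case. There are at most $(k\kappa+1)^{k-1}\le\sqrt N$ possible size vectors. So each trial is balanced with probability at least $N^{-1/2}$, and some trial is balanced with probability $1-o(1)$.

Condition on the clique and on all the partitions, and take the first balanced trial. Its tensor has an all-ones $\kappa\times\dots\times\kappa$ block and independent fair bits elsewhere. After the kernels are applied, it is within total variation $O(N^{-5})$ of $Z+\lambda S$ for some $S\in\mathcal S_\kappa$. This trial accepts with probability $1-o(1)$.

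For large $n$ we have $k\kappa\le(kn)^{1/2-\epsilon/(8k)}$. This contradicts Conjecture 2. ∎

### D.2 Proof of Proposition 9

Tensors of rank at most $r$ form the image of an integer polynomial map of degree $k$ in $knr\le N/2$ variables. Put $d=2kN^2+1$. The rational polynomials of degree at most $d$ in $N$ variables form a space of dimension at least $(d/N)^N$. Composition with the map sends them linearly into a space of dimension at most $(2kd)^{N/2}$. Since $(d/N)^2>2kd$, the kernel contains a nonzero polynomial. Clear its denominators. ∎

### D.3 Proof of Theorem 11

We use an algebraic hybrid argument in the style of Kabanets and Impagliazzo (2004). It suffices to rule out an efficient equation $P$ for rank $n^{1+2\epsilon}$, for every $\epsilon\in(0,1)$. Let $d=\deg P$ and $\rho_j=\min\{n,\lceil n^{1+\epsilon}/j\rceil\}$.

For $1\le K\le n$, define a polynomial map $\Gamma_K$ whose output is the tensor with slices $M_1,\dots,M_n$. The first $K$ slices are free variables, and the others are
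$$M_{j+1}=\sum_{i\le j}s_{ji}M_i+U_jV_j^\top\qquad(K\le j<n).\tag{5}$$
Here the scalars $s_{ji}$ and the $n\times\rho_j$ matrices $U_j,V_j$ are further variables. Each $\Gamma_K$ has integer coefficients and degree at most $n$.

The map $\Gamma_n$ is the identity, so $P\circ\Gamma_n\not\equiv0$. All slices of an output of $\Gamma_1$ lie in the span of
$$n+\sum_{j<n}\rho_j\le2n+n^{1+\epsilon}(1+\ln n)\le n^{1+2\epsilon}$$
rank-one matrices, for large $n$. That output has rank at most $n^{1+2\epsilon}$, so $P\circ\Gamma_1\equiv0$.

Choose $K$ with $P\circ\Gamma_K\equiv0$ and $P\circ\Gamma_{K+1}\not\equiv0$. If $\rho_K=n$, the two maps would have the same image. Hence $\rho_K<n$ and $K\rho_K\ge n^{1+\epsilon}$.

At some point with entries in $\{0,\dots,nd\}$, the polynomial $P\circ\Gamma_{K+1}$ takes a nonzero integer value. This value has $n^{O(1)}$ bits, and so has $n^{O(1)}$ prime factors. There is therefore a prime $10nd<p\le n^{O(1)}$ modulo which $P\circ\Gamma_{K+1}$ is nonzero.

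Given $K+1$ matrices over $\mathbb F_p$, generate the remaining slices by (5) with uniform parameters. Lift the entries to integers, evaluate $P$, and reduce modulo $p$. On a planted MinRank instance the tensor is an output of $\Gamma_K$ over $\mathbb F_p$, so the result is zero. On uniform matrices the result is nonzero with probability at least $1-nd/p\ge9/10$, by the Schwartz–Zippel lemma. This contradicts Conjecture 10. ∎

## Appendix E Proof of Corollary 12

We may assume $\epsilon<1$. Take $r$ and $\kappa$ from Theorem 8, applied with $\epsilon/2$. The map
$$\pi(T)=\sum_{i_1,\dots,i_k}T_{i_1\dots i_k}\,x_{i_1}\cdots x_{i_k}$$
is an integer linear surjection onto the forms of degree $k$. So if $P$ is an efficient equation for a set that contains $\pi(X_r)$, then $P\circ\pi$ is an efficient equation for $X_r$. Theorem 8 forbids this.

Every form in $\pi(X_r)$ is a sum of at most $r$ products of $k$ linear forms, each with $\kappa\le\sqrt n$ terms. It has a homogeneous $\Sigma\Pi\Sigma$ formula of size $O(r\kappa)\le n^{(k+1)/2+\epsilon}$. This proves (b).

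By the polarization identity
$$2^kk!\,\ell_1\cdots\ell_k=\sum_{e\in\{\pm1\}^k}e_1\cdots e_k\,(e_1\ell_1+\dots+e_k\ell_k)^k,$$
such a form has Waring rank at most $2^kr\le n^{k/2+\epsilon}$. This proves (a).

For $k=2$, every matrix in $X_r$ factors as $UV$, where the $r$ columns of $U$ and the $r$ rows of $V$ each have at most $\kappa$ nonzero entries. The total is at most $2r\kappa\le n^{3/2+\epsilon}$. This proves (c). ∎
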